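\documentclass[11pt,letterpaper]{amsart}
\usepackage[margin=1.25in]{geometry}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{note}[theorem]{Note}

\newcommand{\cO}{\mathcal O}
\newcommand{\PP}{\mathbb P}
\newcommand{\CC}{\mathbb C}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\g}{\mathfrak g}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\End}{\operatorname{End}}
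\newcommand{\Def}{\operatorname{Def}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\rk}{\operatorname{rk}}

\title[K\"ahler manifolds without large subvarieties]{Classification of Compact K\"ahler Manifolds Without Large Subvarieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Call a proper subvariety of an $n$-fold \emph{large} if its dimension is at least $n/2$. We obtain three results.
\begin{enumerate}
\item A compact K\"ahler manifold without large subvarieties is a bundle of flag manifolds over a torus or an irreducible holomorphic symplectic manifold.
\item If $n\geq4$ and all proper subvarieties are points or curves, then the manifold is a torus, an irreducible holomorphic symplectic manifold, or a $\PP^1$-bundle over the latter. The third case occurs in dimension five.
\item On any irreducible holomorphic symplectic manifold, the bundles associated with a hyperholomorphic connection of small semisimple holonomy have, apart from trivial summands, cohomology only in the middle degree.
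\end{enumerate}
The new results concern the uniruled case. The base of the bundle is identified by the recent abundance theorem for K\"ahler manifolds.
\end{abstract}
\maketitle

\section{Introduction}

A compact K\"ahler manifold with few subvarieties is expected to be built from tori and symplectic manifolds. Campana, Demailly and Verbitsky \cite{CDV14} showed that a threefold with no nontrivial subvarieties is a torus, and Campana \cite{Cam26} treated fourfolds with no nontrivial subvarieties. Vikash \cite{Vik26} allowed curves. He proved that a compact K\"ahler fourfold without divisors and surfaces is a torus or an irreducible holomorphic symplectic (IHS) manifold. His proof has two parts: the canonical bundle is torsion if it is pseudo-effective, and the uniruled case does not occur.

The first part now has a counterpart in every dimension, namely the abundance theorem for compact K\"ahler manifolds \cite{OAIa,OAIb}. Abundance gives no information about uniruled manifolds. For those, the known general result is bimeromorphic and goes back to Fujiki \cite{Fuj83}; see also \cite{Cam26}. It says that in algebraic dimension zero the general fibre of the rational quotient is almost homogeneous.

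We give a biholomorphic classification in every dimension, including the uniruled case. A proper subvariety $Z$ of a manifold $X$ will be called \emph{large} if
\[
\dim Z\geq\tfrac12\dim X.
\]
On a fourfold, the large subvarieties are the divisors and the surfaces.

\subsection{Main Results}

\begin{theorem}\label{thm:main}
Let $X$ be a compact K\"ahler manifold of dimension $n\geq2$ without large subvarieties. Then there is a locally trivial holomorphic fibre bundle $\pi:X\to Y$ such that:
\begin{enumerate}[label=\textup{(\arabic*)}]
\item the fibre $F$ is a flag manifold, possibly a point, and $\dim F<\dim Y$;
\item $Y$ is a complex torus or an IHS manifold, and has no large subvarieties;
\item no proper subvariety of $X$ maps onto $Y$.
\end{enumerate}
\end{theorem}

The bound $n/2$ is optimal, and nontrivial fibres occur in arbitrarily high dimension.

\begin{example}
Let $Y$ be a very general deformation of the Hilbert scheme of $k\geq2$ points on a K3 surface. It has no nontrivial subvarieties \cite{Ver98}. The proper subvarieties of $Y\times Y$ therefore have at most half its dimension. But $Y\times Y$ is not uniruled, not a torus and not IHS.
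\end{example}

\begin{example}[compare \cite{Cam26}]
For the same $Y$, the bundles $S^j\Omega^1_Y$ are stable and $\operatorname{Pic}Y=0$. So they have no subsheaves of intermediate rank, and every proper subvariety of $\PP(T_Y)$ lies in a fibre. Thus $\PP(T_Y)$, of dimension $4k-1$, has no large subvarieties.
\end{example}

When only curves are allowed we can say more.

\begin{theorem}\label{thm:curves}
Let $X$ be a compact K\"ahler manifold of dimension $n\geq4$ whose proper subvarieties are points and curves. Then $X$ is one of the following:
\begin{enumerate}[label=\textup{(\arabic*)}]
\item a complex torus;
\item an IHS manifold;
\item a $\PP^1$-bundle over an IHS manifold without nontrivial subvarieties.
\end{enumerate}
In particular, $X$ is not uniruled if $n$ is even. Case \textup{(3)} occurs for $n=5$.
\end{theorem}

So the classification in \cite{Vik26} holds in every even dimension $n\geq4$, and fails in dimension five. Torus bases are excluded by the next statement, which is proved in \cite{Vik26} for $m=3$.

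\begin{proposition}\label{prop:torus}
Let $Y$ be a complex torus of dimension $m\geq3$ without nontrivial subvarieties. Then every $\PP^1$-bundle over $Y$ contains a divisor.
\end{proposition}

Our last theorem restricts the bundles over an IHS base. It makes no assumption on the deformation type.

\begin{theorem}\label{thm:vanishing}
Let $Y$ be an IHS manifold of dimension $2k$ with a hyperk\"ahler metric. Consider a hyperholomorphic connection on $Y$ whose holonomy group $K$ is compact, connected and semisimple, and assume $k\geq2\dim K$. Let $V$ be the holomorphic bundle associated with a nontrivial irreducible representation of $K$. Then
\[
H^q(Y,V)=0\qquad\text{for all }q\neq k.
\]
\end{theorem}

We call an IHS manifold \emph{generic} if, for some hyperk\"ahler metric, all its Hodge classes are $SU(2)$-invariant. A very general deformation of any IHS manifold is generic.

\begin{corollary}\label{cor:rigid}
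In Theorem~\ref{thm:main}, suppose that $Y$ is a generic IHS manifold of dimension $2k\geq4\dim\Aut F$. Then $H^q(X,T_{X/Y})=0$ for $q\neq k$. The Kuranishi space of $X$ is smooth and isomorphic to that of $Y$.
\end{corollary}

\begin{note}
The preprints \cite{OAIa,OAIb} are used once, to pass from ``$K_Y$ is nef'' to ``$K_Y$ is torsion''. Without them, Theorem~\ref{thm:main} holds with $Y$ a compact K\"ahler manifold with nef canonical bundle and no large subvarieties. Proposition~\ref{prop:torus}, Theorem~\ref{thm:vanishing} and the fivefold do not depend on them. We do not determine which flag bundles exist over a given base. In particular, we do not know whether $F$ must be a point in Corollary~\ref{cor:rigid}.
\end{note}

\subsection{Idea of the proof}
Take a $K_X$-negative rational curve of least area. If some deformation of it is not free, a determinantal estimate produces a family of non-free curves of dimension at least $n-2$. By bend-and-break this family sweeps out a large subvariety. This step is in the spirit of the Ionescu--Wi\'sniewski inequality. So all the curves are free, and the quotient by them is a smooth fibration, as happens for manifolds with nef tangent bundle \cite{DPS94,KW20}. Fujiki's argument then shows that the general fibre is homogeneous. Its orbit in the Hilbert scheme is affine, so by Hartogs' theorem it cannot degenerate.

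For Proposition~\ref{prop:torus} we show that the second Chern class of a rank two bundle on a torus satisfies a quadratic identity. The underlying algebra is the $\mathfrak{sl}_2$ case of the chiral ring relation of \cite{CDSW02}. The solutions of the identity can be listed, and each of them forces a subvariety.

Theorem~\ref{thm:vanishing} uses the Casimir class of Rozansky--Witten theory \cite{Kap99}. This is a symmetric matrix $\beta$ of $(0,2)$-forms, and it also appears in Markman's work on obstruction maps \cite{Mar24}. We show that its principal minors are pointwise nonnegative. Comparing this with the ring $H^*(Y,\cO_Y)$ shows that $\det\beta$ is nonzero in cohomology. It follows that the class of $\beta$ is invariant under the holonomy, and hard Lefschetz gives the vanishing.

\subsection{Notation and conventions}
\begin{description}
\item[Subvariety] An irreducible closed analytic subset. It is \emph{nontrivial} if it is proper and of positive dimension.
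\item[IHS manifold] A simply connected compact K\"ahler manifold whose holomorphic $2$-forms are the multiples of one symplectic form. K3 surfaces are included.
\item[Flag manifold] A projective manifold that is homogeneous under a linear algebraic group.
\item[$\iota_\xi$] Contraction with a vector $\xi$.
\item[$\Def(X)$] The Kuranishi space of $X$.
\end{description}

\section{Preliminaries}

\subsection{The canonical bundle}
We use the following two theorems.

\begin{theorem}[{\cite[Theorem 1.3]{CH20}, \cite[Theorem 1.1]{Ou25}}]\label{thm:CH}
If the canonical bundle of a compact K\"ahler manifold $X$ is not nef, then $X$ contains a rational curve $C$ with $K_X\cdot C<0$.
\end{theorem}

\begin{theorem}[\cite{OAIa,OAIb}]\label{thm:abundance}
If the canonical bundle of a compact K\"ahler manifold is nef, then it is semiample.
\end{theorem}

Theorem~\ref{thm:abundance} is proved in \cite{OAIa} assuming logarithmic Iitaka subadditivity, and that assumption is proved in \cite{OAIb}.

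\subsection{Rational curves}\label{sec:curves}
We refer to \cite{Kol96}, and to \cite{Fuj78} for cycle spaces of K\"ahler manifolds. A map $u:\PP^1\to X$ is \emph{free} if $H^1(\PP^1,u^*T_X(-1))=0$. A family of non-free curves does not cover $X$. Every component of the space of maps through $u$ has dimension at least $\dim X-\deg u^*K_X$.

Let $(X,\omega)$ be a compact K\"ahler manifold containing a $K_X$-negative rational curve. Choose such a curve of least area, and let $\gamma$ be its homology class. Let $\mathcal H$ be the reduced space of maps $\PP^1\to X$ of class $\gamma$. By minimality, these maps are birational onto their images. A limit of their image cycles has rational components, one of which is $K_X$-negative. So the limit is again reduced and irreducible. Hence
\[
\mathcal M=\mathcal H/\operatorname{PGL}_2
\]
is a compact complex space in Fujiki's class $\mathcal C$. It carries a $\PP^1$-bundle $\mathcal U\to\mathcal M$ with an evaluation map $e:\mathcal U\to X$.

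\begin{lemma}[Bend-and-break]\label{lem:bb}
The map $\mathcal U\times_{\mathcal M}\mathcal U\to X\times X$ has finite fibres away from the diagonal.
\end{lemma}

\begin{proof}
Let $B$ be a K\"ahler desingularization of a component of such a fibre. The induced $\PP^1$-bundle $S\to B$ has two disjoint sections, each contracted by $e$. The class $e^*[\omega]$ vanishes on both, so it is a multiple of the class of either one. Hence $e^*[\omega]^2=0$, and $e(S)$ is a curve. Its normalization has finitely many points over two given points of $X$. So $B$ is a point.
\end{proof}

\subsection{Hyperholomorphic bundles}\label{sec:hyper}
Let $Y$ be an IHS manifold of dimension $2k$, with a hyperk\"ahler metric and symplectic form $\sigma$. Then
\[
H^*(Y,\cO_Y)=\CC[\bar\sigma]/(\bar\sigma^{k+1}).
\]
A connection with compact structure group is \emph{hyperholomorphic} if its curvature has type $(1,1)$ for all the induced complex structures. It is then Yang--Mills, hence real analytic.

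\begin{theorem}[Verbitsky \cite{Ver96}]\label{thm:Ver}
\leavevmode
\begin{enumerate}[label=\textup{(\arabic*)}]
\item The Hermite--Einstein connection of a stable bundle with $SU(2)$-invariant $c_1$ and $c_2$ is hyperholomorphic.
\item If $V$ is hyperholomorphic and $q\leq k$, then $\bar\sigma^{k-q}:H^q(Y,V)\to H^{2k-q}(Y,V)$ is an isomorphism.
\end{enumerate}
\end{theorem}

If $Y$ is generic, then all its subvarieties are trianalytic \cite{Ver95}. The normalization of a trianalytic subvariety is a compact hyperk\"ahler manifold on which $\sigma$ is symplectic \cite{Ver99}.

\section{Proof of the Main Theorems}

\subsection{The quotient by minimal rational curves}
In this subsection $X$ is as in Theorem~\ref{thm:main} and contains a $K_X$-negative rational curve. We keep the notation of Section~\ref{sec:curves}, and put $\ell=-K_X\cdot\gamma\geq1$. Divisors are large, so $X$ has none.

\begin{lemma}\label{lem:free}
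Every map in $\mathcal H$ is free.
\end{lemma}

\begin{proof}
Suppose that $u_0\in\mathcal H$ is not free. Let $\mathcal H'$ be a component through $u_0$, so that $\dim\mathcal H'\geq n+\ell$. Near $u_0$ there is a map of vector bundles $d:A^0\to A^1$ on $\mathcal H'$ whose kernel and cokernel at $u$ are $H^0$ and $H^1$ of $u^*T_X(-1)$. Riemann--Roch gives $\rk A^0-\rk A^1=\ell$.

The differential of $u$ embeds the two-dimensional space $H^0(T_{\PP^1}(-1))$ in the kernel of $d$ at $u$. So $d$ factors through a quotient bundle of $A^0$ of rank $\rk A^1+\ell-2$. If $\ell=1$, then $d$ is nowhere surjective. If $\ell\geq2$, every component of the locus where $d$ is not surjective has codimension at most $\ell-1$. In both cases the non-free locus has dimension at least $n+1$ at $u_0$.

Thus $\mathcal M$ contains a subvariety $\mathcal N$ of non-free curves with $\dim\mathcal N\geq n-2$. These curves sweep out a proper subvariety $Z\subset X$. Lemma~\ref{lem:bb} gives
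\[
2\dim Z\geq\dim\mathcal N+2\geq n.
\]
So $Z$ is large, a contradiction.
\end{proof}

\begin{lemma}\label{lem:quotient}
There is a holomorphic submersion $X\to X_1$ with connected positive-dimensional fibres on which $-K_X$ is ample. The base $X_1$ is a compact K\"ahler manifold of dimension at least two without large subvarieties.
\end{lemma}

\begin{proof}
Replace $\mathcal M$ by one of its connected components. By Lemma~\ref{lem:free}, it is a compact manifold and $e$ is a surjective submersion. Let $\mathcal V=\mathcal U\times_{\mathcal M}\mathcal U$, with its two evaluation maps $s,t$. Let
\[
\mathcal V_r=\mathcal V\times_X\dots\times_X\mathcal V
\]
be the space of chains of $r$ curves. It is smooth and compact. The initial point $s$ and the final point $t$ define submersions $\mathcal V_r\to X$. Choose $r$ and a connected component $W\subset\mathcal V_r$ such that the subvariety $R=(s,t)(W)$ of $X\times X$ has the largest possible dimension $n+f$. Note that $f\geq1$.

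\begin{claim}
For every $x\in X$, the fibre $R_x\subset X$ is the set of points joined to $x$ by a chain.
\end{claim}

\begin{proof}
A component of $W\times_X\mathcal V$ is a $\PP^1$-bundle over a component of $W\times_X\mathcal U$, and the latter maps onto $W$. Taking the two marked points on the last curve to be equal, we see that its image in $X\times X$ contains $R$. By maximality the image equals $R$. So $R_x$ is stable under adding a curve to a chain. It is nonempty and consists of points joined to $x$. The claim follows.
\end{proof}

Thus $R$ is an equivalence relation with connected classes. For a chain $w\in\mathcal V_r$ put
\[
S_w=dt(\ker ds)\subset T_{t(w)}X.
\]
The rank of $(s,t)$ at $w$ is $n+\dim S_w$, so $\dim S_w\leq f$. Adding a curve replaces $S_w$ by $dt(ds^{-1}S_w)$, computed on $\mathcal V$. This does not lower the dimension, since $s,t:\mathcal V\to X$ are submersions of the same relative dimension.

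Fix $x\in X$. Every component of $R_x$ has dimension at least $f$, and $R_x=t(W\cap s^{-1}(x))$. Hence $R_x$ has pure dimension $f$, and some chain $w$ starting at $x$ has $\dim S_w=f$. Follow $w$ by its reverse. Near the resulting closed chain, $(s,t)$ has constant rank $n+f$. Its local image is a submanifold $R'\subset R$ that is submersive over the first factor. Doing the same with the chains near $w$ shows that $R'$ contains a neighbourhood of $(x,x)$ in the diagonal. So
\[
\mathcal D_{x'}=T_{x'}R'_{x'}
\]
defines a holomorphic subbundle of $T_X$ of rank $f$ near $x$.

Whenever $x'$ is a smooth point of its class, $\mathcal D_{x'}$ is the tangent space to that class. Such points are dense in $X$. The local subbundles therefore glue to an integrable subbundle of $T_X$, and its leaves are the classes. In particular, the classes are compact submanifolds. They are K\"ahler and rationally chain connected, hence projective \cite{Cam81} and simply connected. By Reeb stability they are the fibres of a holomorphic submersion $X\to X_1$.

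Every curve in a fibre is numerically equivalent, in that fibre, to a rational combination of curves of $\mathcal M$ \cite[IV.3.13.3]{Kol96}. The fibre has no holomorphic $2$-forms. So $c_1(-K_X)$ restricts to a positive multiple of $[\omega]$, and is ample on the fibre.

The fibre integral of $\omega^{f+1}$ is a K\"ahler form on $X_1$. Since $X$ is not projective, the fibres are proper subvarieties. Hence $f<n/2$ and $\dim X_1\geq2$. Finally, the preimage of a large subvariety of $X_1$ would be large in $X$.
\end{proof}

\subsection{The fibres and the base}

\begin{lemma}\label{lem:bundle}
Let $\pi:X\to Y$ be a smooth projective morphism of compact connected complex manifolds, with connected fibres. Assume that $Y$ has no divisors and that no proper subvariety of $X$ maps onto $Y$. Then $\pi$ is a locally trivial bundle of flag manifolds.
\end{lemma}

\begin{proof}
Choose a relatively very ample line bundle $L$ with no higher cohomology on the fibres. Let $\mathcal P\to Y$ be the frame bundle of $\pi_*L$, with structure group $\Gamma=\operatorname{GL}_{N+1}$. A frame embeds the corresponding fibre in $\PP^N$. This defines an equivariant holomorphic map
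\[
\psi:\mathcal P\longrightarrow\operatorname{Hilb}(\PP^N).
\]
Let $Z$ be the Zariski closure of its image. An invariant rational function on $Z$ gives a meromorphic function on $Y$, which is constant because $Y$ has no divisors. By Rosenlicht's theorem, $Z$ has an open orbit $O=\Gamma/A$, where $A$ is the stabilizer of a fibre $F\subset\PP^N$. The set $\psi^{-1}(Z\setminus O)$ is the preimage of a proper analytic subset $B\subset Y$, of codimension at least two.

Suppose that $F'\subsetneq F$ is a nonempty Zariski closed $A$-invariant subset. Take the closure of the $\Gamma$-translates of $F'$ in the universal family over $Z$. Its pullback descends to a proper analytic subset of $X$ that maps onto $Y$. This is excluded, so $A$ is transitive on $F$, and $F$ is a flag manifold.

The radical of $A$ has a fixed point on $F$. Being normal, it fixes all of $F$. Since $F$ is irreducible and spans $\PP^N$, the radical consists of scalars. Hence $A$ is reductive and $O$ is affine. By Hartogs' theorem, the map $\psi:\mathcal P|_{Y\setminus B}\to O$ extends to a map $\mathcal P\to O$. The extension equals $\psi$ by continuity, so $B$ is empty. Local sections of $\Gamma\to O$ now trivialize $\pi$.
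\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Apply Lemma~\ref{lem:quotient} repeatedly. We obtain a smooth projective morphism $\pi:X\to Y$ with connected fibres, where $Y$ is compact K\"ahler of dimension at least two, and has no large subvarieties and no $K_Y$-negative rational curves. By Theorem~\ref{thm:CH}, $K_Y$ is nef. The fibres of $\pi$ are not large, so $\dim Y>n/2$. This gives (3), and Lemma~\ref{lem:bundle} gives (1).

By Theorem~\ref{thm:abundance}, $K_Y$ is semiample. It is torsion because $Y$ has no divisors. By \cite{Bea83}, $Y=Y'/\Delta$, where the finite group $\Delta$ acts freely and $Y'$ is a product of a torus, IHS manifolds and projective Calabi--Yau manifolds. The manifold $Y'$ has no large subvarieties. So it has a single factor and is not projective.

Suppose that $Y'$ is IHS. Since $Y$ is not projective, it has a nonzero holomorphic $2$-form. So $\Delta$ preserves the symplectic form. Then $\chi(\cO_Y)=\chi(\cO_{Y'})\neq0$, and $\Delta$ is trivial.

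Suppose that $Y'$ is a torus. Let $g$ be the linear part of an element of $\Delta$. Since the action is free, $1$ is an eigenvalue of $g$. If $g\neq1$, the kernel and the image of $g-1$ give two proper subtori whose dimensions add up to $\dim Y'$. One of them is large. So $\Delta$ consists of translations, and $Y$ is a torus.
\end{proof}

\subsection{Bundles over tori}
We begin with linear algebra. Recall that $\alpha\in\bigwedge^2U$ is decomposable if and only if $\alpha^2=0$. A linear space of decomposable elements either lies in $u\wedge U$ for some $u\in U$, or equals $\bigwedge^2U'$ with $\dim U'=3$.

\begin{lemma}\label{lem:linear}
Let $W,U$ be complex vector spaces of dimension $m\geq3$. Let $\varphi:\bigwedge^2W\to\bigwedge^2U$ be a linear map with $\varphi(\xi\wedge\eta)^2=0$ for all $\xi,\eta$. Assume that the image of $\varphi$ lies in no subspace $u\wedge U$, and in no subspace $\bigwedge^2U'$ with $U'\subsetneq U$. Then one of the following holds:
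\begin{enumerate}[label=\textup{(\alph*)}]
\item $\varphi=\bigwedge^2h$ for an isomorphism $h:W\to U$;
\item $m=4$ and $\varphi=*\circ\bigwedge^2h$ for an isomorphism $h:W\to U^*$, where $*:\bigwedge^2U^*\to\bigwedge^2U$ is given by a volume form.
\end{enumerate}
\end{lemma}

\begin{proof}
If $m=3$, every plane in $\bigwedge^2U$ has the form $u\wedge U$. So $\varphi$ is an isomorphism, and (a) holds. Let $m\geq4$ and put $L_\xi=\varphi(\xi\wedge W)$. For general $\xi,\eta$, the element $\varphi(\xi\wedge\eta)$ is nonzero and lies in $L_\xi\cap L_\eta$. If the general $L_\xi$ were a line, that line would be the whole image of $\varphi$. So $\dim L_\xi\geq2$.

\medskip\noindent\textbf{Case 1: $L_\xi\subset u(\xi)\wedge U$ for general $\xi$.}
The vector $u(\xi)$ is unique up to scale, so it defines a rational map $u:\PP(W)\dashrightarrow\PP(U)$. By hypothesis $u$ is not constant. So $\varphi(\xi\wedge\eta)$ is a nonzero multiple of $u(\xi)\wedge u(\eta)$ for general $\xi,\eta$, and the image of $u$ spans $\PP(U)$. Also, the composition of $u$ with the projection from a general point $u(\xi)$ is linear.

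The image of a general line therefore lies in a plane through $u(\xi)$, for every general $\xi$. If this image spanned a plane, that plane would contain the whole image of $u$, which is impossible for $m\geq4$. So $u$ maps a general line onto a line. Projecting from $u(\xi)$ shows that it does so with degree one. Thus $u$ is induced by a linear isomorphism $h$. Every decomposable element is then an eigenvector of $(\bigwedge^2h)^{-1}\varphi$. This map is therefore a scalar, and (a) holds after rescaling $h$.

\medskip\noindent\textbf{Case 2: $L_\xi=\bigwedge^2U_\xi$ with $\dim U_\xi=3$ for general $\xi$.}
Any two of the spaces $U_\xi$ meet in dimension at least two. So they contain a common plane or lie in a common four-dimensional space. They are not all equal, so a common plane would make the image of $\varphi$ a line. Hence $m=4$. The map $*$ exchanges the two kinds of maximal linear spaces of decomposable elements. So Case 1 applies to $*^{-1}\circ\varphi$, and gives (b).
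\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:torus}]
Suppose that there is a $\PP^1$-bundle without divisors. We start as in \cite{Vik26}. Pulling back by $[2]:Y\to Y$ kills the obstruction in $H^2(Y,\ZZ/2)$ to lifting the structure group to $\operatorname{SL}_2$. So we may assume that the bundle is $\PP(E)$ with $\det E=\cO_Y$. A subsheaf of $E$ of rank one would give a divisor. Hence $E$ is stable for every K\"ahler class $\omega$. It is not unitary flat, since $\pi_1(Y)$ is abelian. By \cite{UY86} and L\"ubke's inequality, $\kappa=c_2(E)$ satisfies
\begin{equation}\label{eq:positive}
\kappa\cdot\omega^{m-2}>0\qquad\text{for every K\"ahler class }\omega.
\end{equation}

Write $H_1(Y,\CC)=W\oplus\overline W$, where $W$ is the space of holomorphic vector fields. Let $U$ be the space of constant $(0,1)$-forms. Regard $\kappa$ as a constant form, and put
\[
\varphi(\xi\wedge\eta)=\iota_\eta\iota_\xi\kappa\in\textstyle\bigwedge^2U=H^2(Y,\cO_Y).
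\]

\begin{claim}
We have $\varphi(\xi\wedge\eta)^2=0$ for all $\xi,\eta\in W$.
\end{claim}

\begin{proof}
Let $\nabla$ be a Chern connection on $E$ with traceless curvature $R$. Put $x=\iota_\xi R$ and $y=\iota_\eta R$. These are $\bar\partial$-closed $(0,1)$-forms with values in $\mathfrak{sl}(E)$. A nonzero constant multiple of $\tr(x\wedge y)$ represents $\varphi(\xi\wedge\eta)$. Since $Y$ is flat, $\bar\partial(\nabla_\xi x)=\pm[x,x]$. So $\tr([x,x]\wedge[y,y])$ is $\bar\partial$-exact.

Identify $\mathfrak{sl}_2$ with $\CC^3$ and its cross product. The components of $x$ and $y$ anticommute, so
\[
(x\times x)\cdot(y\times y)=\sum_{b,c}(x_bx_cy_by_c-x_bx_cy_cy_b)=-2(x\cdot y)^2.
\]
Hence $\tr(x\wedge y)^2$ is $\bar\partial$-exact.
\end{proof}

The spaces $\{v:\iota_v\kappa=0\}\subset H_1(Y,\CC)$ and $\{u:u\wedge\kappa=0\}\subset H^1(Y,\CC)$ are rational Hodge substructures. They are proper because $\kappa\neq0$ and $m\geq3$. They vanish because $Y$ has no nontrivial subtori. So Lemma~\ref{lem:linear} applies.

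In case (a), $\kappa=\theta^2$ for a nondegenerate complex $(1,1)$-form $\theta$. Suppose that $\theta'^2=\theta^2$ for another $2$-form $\theta'$. Contracting with a vector $v$ and multiplying by $\iota_v\theta'$ gives
\[
\iota_v\theta'\wedge\iota_v\theta\wedge\theta=0.
\]
Since $\theta$ has rank at least six, $\iota_v\theta'$ is proportional to $\iota_v\theta$ for every $v$. So $\theta'=\pm\theta$. The line $\CC\theta$ is therefore stable under $\Aut(\CC)$, and it contains a nonzero rational class $\theta_0$. Write $\kappa=c\,\theta_0^2$, and let $\lambda_1,\dots,\lambda_m$ be the eigenvalues of $\theta_0$. Applying \eqref{eq:positive} to diagonal K\"ahler forms gives $c\lambda_i\lambda_j\geq0$ for all $i\neq j$. As $m\geq3$, the $\lambda_i$ all have the same sign. Then $Y$ is projective, a contradiction.

In case (b), use $h$ to identify $W$ with $U^*=\overline W$ complex linearly. The value of $\kappa$ on two vectors of $W$ and two vectors of $\overline W$ is then the value of a volume form of $W$. Let $\mathfrak s\subset\End H_1(Y,\CC)$ be the Lie algebra annihilating $\kappa$. It is defined over $\QQ$. It contains the complex structure $I$ and the diagonal copy of $\mathfrak{sl}(W)$, and it is graded by $\ad I$.

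An element $A\in\operatorname{Hom}(W,\overline W)=\End W$ lies in $\mathfrak s$ only if
\[
A\xi\wedge\eta\wedge\zeta+\xi\wedge A\eta\wedge\zeta+\xi\wedge\eta\wedge A\zeta=0
\qquad\text{for all }\xi,\eta,\zeta\in W.
\]
This forces $A=0$, and the same holds for $\operatorname{Hom}(\overline W,W)$. So $\mathfrak s$ preserves $W$ and $\overline W$, and its commutant is $\CC\oplus\CC I$. The commutant is defined over $\QQ$, so it contains a rational endomorphism $a+bI$ with $b\neq0$. A nonzero rational vector and its image span an elliptic curve in $Y$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:curves}]
Curves are not large when $n\geq4$. So Theorem~\ref{thm:main} applies, and $F$ is a point or $\PP^1$. If $F=\PP^1$, then $Y$ has dimension at least three and no nontrivial subvarieties. By Proposition~\ref{prop:torus}, it is not a torus. The example for $n=5$ is given in Section~\ref{sec:example}.
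\end{proof}

\subsection{Bundles over symplectic manifolds}

\begin{proof}[Proof of Theorem~\ref{thm:vanishing}]
Put $D=\dim K\geq3$. Let $\g$ denote both the complexified Lie algebra of $K$ and the adjoint bundle. Choose a local real orthonormal frame $e_1,\dots,e_D$ of $\g$, and write the curvature as $\sum R_ae_a$. For $\xi\in T^{1,0}Y$ put
\[
f_a(\xi)=\iota_\xi R_a\in\Lambda^{0,1}.
\]
The complex structure $J$, composed with conjugation, defines parallel antilinear maps $j$ on $T^{1,0}Y$ and on $\Lambda^{0,1}$, with $j^2=-1$. The forms $R_a$ are real and $J$-invariant, so $f_a(j\xi)=jf_a(\xi)$.

Let $u_1,ju_1,\dots,u_k,ju_k$ be an orthonormal basis of $\Lambda^{0,1}$. The form $\tau=\sum u_i\wedge ju_i$ is a nonzero constant multiple of $\bar\sigma$. By the Gram--Schmidt process, for any $v_1,\dots,v_N\in\Lambda^{0,1}$ we have
\begin{equation}\label{eq:gram}
v_1\wedge jv_1\wedge\dots\wedge v_N\wedge jv_N\wedge\tau^{k-N}=c\,\tau^k\qquad\text{with }c\geq0.
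\end{equation}
Here $c>0$ exactly when the $2N$ forms are independent.

Let $\varepsilon_1,\dots,\varepsilon_{2k}$ be an orthonormal basis of $T^{1,0}Y$. The tensor $\sum\varepsilon_p\otimes j\varepsilon_p$ is a parallel bivector. So
\[
\beta_{ab}=\sum_p f_a(\varepsilon_p)\wedge f_b(j\varepsilon_p)
\]
is symmetric in $a,b$, and defines a $\bar\partial$-closed $(0,2)$-form $\beta$ with values in $S^2\g$. Let $\Phi_N$ be the sum of the principal $N\times N$ minors of $\beta$. It is a global $\bar\partial$-closed $(0,2N)$-form. Wick's formula for the standard complex Gaussian measure $\mu$ on $T^{1,0}_yY$ gives
\begin{equation}\label{eq:wick}
\Phi_N(y)=\int\sum_{|A|=N}\ \bigwedge_{a\in A}\bigl(f_a(\xi)\wedge f_a(j\xi)\bigr)\,d\mu(\xi),
\end{equation}
where $A$ runs over the subsets of $\{1,\dots,D\}$.

\begin{claim}\label{claim:det}
The class of $\det\beta$ in $H^{2D}(Y,\cO_Y)$ is a positive multiple of $\tau^D$.
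\end{claim}

\begin{proof}
For $\xi\in T^{1,0}_yY$ define
\[
\phi_\xi:\g_y\oplus\g_y\to\Lambda^{0,1}_y,\qquad
(v,w)\mapsto\sum_a\bigl(v_af_a(\xi)+w_af_a(j\xi)\bigr).
\]
Its image $Q_\xi$ is $j$-invariant, so it has even dimension. Let $2N$ be the maximum of $\dim Q_\xi$ over all $y$ and $\xi$. By \eqref{eq:gram} and \eqref{eq:wick}, $\Phi_N\wedge\tau^{k-N}$ is $\tau^k$ times a nonnegative function that is not identically zero. So $[\Phi_N]$ is a positive multiple of $\tau^N$. It remains to prove that $N=D$.

Since $2N\leq2D\leq k$, we have $[\Phi_N]^2\neq0$. So the form $\Phi_N^2$ is nonzero somewhere. By \eqref{eq:wick}, there are $y$ and $\xi,\eta\in T^{1,0}_yY$ with
\begin{equation}\label{eq:independent}
\dim Q_\xi=\dim Q_\eta=2N,\qquad Q_\xi\cap Q_\eta=0.
\end{equation}
This is an open condition on $(y,\xi,\eta)$.

For real $t$, the rank of $\phi_\xi+t\phi_\eta=\phi_{\xi+t\eta}$ never exceeds that of $\phi_\xi$. This implies $\phi_\eta(\ker\phi_\xi)\subset Q_\xi$. By \eqref{eq:independent}, $\phi_\eta(\ker\phi_\xi)=0$. This holds for an open set of $\eta$, hence for all $\eta$. Separating the parts that are linear and antilinear in $\eta$, we find
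\[
\ker\phi_\xi=\mathfrak n_y\oplus\mathfrak n_y,\qquad
\mathfrak n_y=\Bigl\{v\in\g_y:\sum v_aR_a=0\Bigr\}.
\]
So near $y$ the spaces $\mathfrak n_y$ form a real subbundle $\mathfrak n$ of rank $D-N$.

Choose the frame so that the $e_b$ with $b>N$ span $\mathfrak n$, and let $(\theta_{ba})$ be the connection matrix. For $b>N$, the Bianchi identity reads $\sum_{a\leq N}\theta_{ba}\wedge R_a=0$. Contracting with $\xi$ and $\eta$ gives
\[
\sum_{a\leq N}\bigl(\theta_{ba}(\xi)f_a(\eta)-\theta_{ba}(\eta)f_a(\xi)\bigr)=0.
\]
The $2N$ forms appearing here are independent by \eqref{eq:independent}. So $\theta_{ba}(\xi)=0$ for an open set of $\xi$, and the real form $\theta_{ba}$ vanishes. Thus $\mathfrak n^\perp$ is parallel near $y$. It therefore contains the values of the curvature and of all its covariant derivatives. For a real analytic connection, these values span the holonomy algebra \cite[II.10]{KN63}. Hence $\mathfrak n=0$ and $N=D$.
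\end{proof}

Let $V$ be any associated bundle, and let $x$ be a $\bar\partial$-closed $V$-valued $(0,q)$-form. The form $\sum_aR_a\wedge e_ax=\bar\partial(\nabla^{1,0}x)$ is exact. Multiply it by the curvature and contract with the parallel bivector. This gives
\begin{equation}\label{eq:natural}
\Bigl[\sum_{a,b}e_b\otimes\beta_{ba}\wedge e_ax\Bigr]=0\quad\text{in }H^{q+2}(Y,\g\otimes V).
\end{equation}
The adjugate matrix of $\beta$ is also a global $\bar\partial$-closed form. Multiplying \eqref{eq:natural} by it and using Claim~\ref{claim:det}, we get
\[
\tau^D\Bigl[\sum_ae_a\otimes e_ax\Bigr]=0.
\]
If the representation has no invariant vectors, the map $x\mapsto\sum e_a\otimes e_ax$ has an equivariant left inverse. In that case $\tau^D[x]=0$.

Apply this to the component $\beta_0$ of $\beta$ in the sum of the nontrivial summands of $S^2\g$. Since $D\leq k-2$, Theorem~\ref{thm:Ver}(2) gives $[\beta_0]=0$. Therefore
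\[
[\beta]=\tau\sum_ib_iC_i,
\]
where $C_i$ is the Casimir tensor of the $i$-th simple factor of $\g$. The curvature has a nonzero component in each factor. Taking the trace of $\beta$ on that factor and using \eqref{eq:gram} gives $b_i>0$.

Now let the representation be nontrivial and irreducible. Then $\sum b_iC_i$ acts on it by a nonzero scalar. Applying the action $\g\otimes V\to V$ to \eqref{eq:natural} gives $\tau[x]=0$. So $\bar\sigma$ acts by zero on $H^*(Y,V)$. By Theorem~\ref{thm:Ver}(2), only $H^k(Y,V)$ can be nonzero.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:rigid}]
We may assume that $F$ is not a point, so $k\geq6$. Since $Y$ is simply connected, $X=P\times_GF$ for a principal bundle $P$ with semisimple group $G=\Aut^0F$. A connected algebraic subgroup of $G$ that is transitive on $F$ is semisimple, because its radical acts trivially. So a proper parabolic subgroup has a proper closed orbit in $F$. By Theorem~\ref{thm:main}(3), $P$ has no meromorphic reduction to such a subgroup. Hence $P$ is stable, and it has a Hermite--Einstein connection \cite{AB01}. Since $Y$ is generic, Theorem~\ref{thm:Ver}(1) applies to the stable summands of $\ad P$. So this connection is hyperholomorphic.

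Let $K$ be the closure of the holonomy group. It is connected, and $P$ reduces holomorphically to $K_\CC$. By Theorem~\ref{thm:main}(3) again, $K_\CC$ is transitive on $F$. So $K$ is semisimple, and the holonomy group, being a dense connected Lie subgroup, is $K$ itself. Every holomorphic vector field on $F$ has a zero, so no nonzero one is $K$-invariant. Theorem~\ref{thm:vanishing} now gives
\[
H^q(X,T_{X/Y})=H^q(Y,\ad P)=0\qquad\text{for }q\neq k.
\]
Kodaira's stability theorem \cite{Kod63} gives a map $\Def(X)\to\Def(Y)$, and the vanishing shows that it is bijective on tangent spaces. Since $H^2(Y,\ad P)=0$, the bundle $P$ extends over the Kuranishi family of $Y$. So the map has a section. As $\Def(Y)$ is smooth, the map is an isomorphism.
\end{proof}

\section{Examples}\label{sec:example}

We finish the proof of Theorem~\ref{thm:curves} by constructing a uniruled compact K\"ahler fivefold whose only nontrivial subvarieties are curves. It is a divisor in an IHS sixfold. In this section $q$ denotes the Beauville--Bogomolov form.

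\subsection{A smooth theta divisor}
Let $S\subset\PP^3$ be a smooth quartic with $\operatorname{Pic}S=\ZZ H$. All its plane sections are integral. Let $M$ be the moduli space of torsion-free sheaves of rank one and Euler characteristic zero on these curves. Their Mukai vector is $v=(0,H,0)$. The space $M$ is an IHS sixfold of $K3^{[3]}$-type, and $H^2(M,\ZZ)=v^\perp$ has discriminant $4$; see \cite[Section 2.1]{Mar13}. Let $\Theta\subset M$ be the determinantal divisor of sheaves with a nonzero section. Its class is $\pm(1,0,1)$, so $q(\Theta)=-2$.

A sheaf $\mathcal F$ on a plane section $C$ lies in $\Theta$ exactly when $\mathcal F=I_Z^\vee$ for a subscheme $Z\subset C$ of length two. Since $\omega_C$ is very ample,
\[
h^0(\mathcal F)=h^1(I_Z\otimes\omega_C)=1.
\]
The Petri map $H^0(\mathcal F)\otimes H^0(\omega_C\otimes\mathcal F^\vee)\to H^0(\omega_C)$ is nonzero because $C$ is integral. So $\Theta$ is smooth at $\mathcal F$. It follows that $\Theta$ is isomorphic to the variety of pairs $Z\subset C$, which is a $\PP^1$-bundle
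\[
\pi:\Theta\longrightarrow Y_0=S^{[2]}.
\]

The Fujiki relation $\int_Ma^6=15q(a)^3$ shows that $\Theta^\perp\subset H^2(M,\QQ)$ consists of the classes of degree zero on the fibres of $\pi$. Since $K_\Theta=\Theta|_\Theta$, it also gives, for $a\in\Theta^\perp$,
\begin{equation}\label{eq:numbers}
\int_\Theta K_\Theta\,a^4=-6q(a)^2,\qquad
\int_\Theta K_\Theta^3\,a^2=12q(a),\qquad
\int_\Theta K_\Theta^5=-120.
\end{equation}
On $Y_0$ the Fujiki relation is $\int a^4=3q(a)^2$. So restriction embeds $\Theta^\perp$ isometrically in $H^2(Y_0,\QQ)$, as a subspace of rank $22$.

This subspace contains an ample class. Indeed, $S$ contains no lines, so $Y_0$ is finite over the Grassmannian of lines in $\PP^3$. Let $h$ be the pullback of the Pl\"ucker class. Let $l$ be the pullback to $M$ of the hyperplane class of $|H|$. Then $K_\Theta=\pi^*h-2l|_\Theta$, so $\pi^*h=(\Theta+2l)|_\Theta$.

\subsection{Its very general deformation}
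The divisor $\Theta$ is prime exceptional. By \cite{Mar13}, it deforms with $M$ over the hypersurface of $\Def(M)$ where its class stays of type $(1,1)$. Choose a very general point of this hypersurface close to the origin, and let $X$ be the corresponding deformation of $\Theta$. It is a compact K\"ahler fivefold. By \cite{Kod63}, it is a $\PP^1$-bundle $\pi:X\to Y$ over a small deformation $Y$ of $Y_0$.

The Hodge structure $\Theta^\perp\subset H^2(Y,\QQ)$ is very general. So it is irreducible and has only scalar endomorphisms. Moreover, every Hodge class on $Y$ is invariant under the Lie algebra $\mathfrak{so}(\Theta^\perp)$, which acts on $H^*(Y)$ by \cite{Ver96b}.

\begin{claim}
The fourfold $Y$ has no nontrivial subvarieties.
\end{claim}

\begin{proof}
The $(1,1)$-part of $h$ is a K\"ahler class on $Y$ that lies in $\Theta^\perp\otimes\RR$. For the corresponding hyperk\"ahler metric, $\mathfrak{su}(2)\subset\mathfrak{so}(\Theta^\perp\otimes\RR)$. So $Y$ is generic. By Section~\ref{sec:hyper}, the normalization $Z$ of a nontrivial subvariety is a K3 surface or a two-dimensional torus, and $\sigma|_Z\neq0$.

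Then $\Theta^\perp$ injects into $H^2(Z,\QQ)$. Since it has rank $22$, the surface $Z$ is a K3 surface and the injection is an isomorphism of Hodge structures. The intersection form of $Z$ is thus a rational multiple of $q$. In even rank, scaling does not change the discriminant modulo squares. But the discriminant is $-1$ for a K3 surface and $-2$ for $\Theta^\perp$, a contradiction.
\end{proof}

\begin{claim}
The only nontrivial subvarieties of $X$ are the fibres of $\pi$.
\end{claim}

\begin{proof}
By the previous claim, any other nontrivial subvariety is a divisor $\Sigma$ mapping onto $Y$. Suppose that its degree over $Y$ is at least two. Its discriminant is a nonzero section of a line bundle on $Y$, so it has no zeros. Then $\Sigma\to Y$ is a connected \'etale cover, which is impossible because $Y$ is simply connected.

So the degree is one. The set of fibres contained in $\Sigma$ is locally cut out by two equations in $Y$, and is therefore empty. Thus $\Sigma$ is a section. Let $c\in H^2(Y,\ZZ)$ be the class of its normal bundle. Then $K_X=-2\Sigma+\pi^*c$ and $K_X^2=\pi^*c^2$. The Hodge class $c$ is orthogonal to $\Theta^\perp$. Hence, for $a\in\Theta^\perp$,
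\[
\int_XK_X^3\,a^2=-2q(c)q(a),\qquad\int_XK_X^5=-6q(c)^2.
\]
Comparing the first equality with \eqref{eq:numbers} gives $q(c)=-6$. The second then gives $\int_XK_X^5=-216$, whereas \eqref{eq:numbers} gives $-120$. This contradiction proves the claim.
\end{proof}

\end{document}
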